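\documentclass[11pt,a4paper,notitlepage]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{cnd}{Condition}[section]
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ex}{\operatorname{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title{Optimal estimation of the trace distance and the fidelity of two quantum states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two unknown quantum states of dimension $d$ are available in $n$ copies each, and their trace distance or their Uhlmann fidelity is to be estimated. The trace distance is expressed through a L\'evy measure, and an estimator is obtained by plugging an unbiased estimator of a determinant into the differentiated L\'evy--Khintchine formula. It is shown that both quantities can be estimated to accuracy $\varepsilon$ from
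$O\bigl(d^2/\{(\varepsilon\log d)^2+(\varepsilon\log d)^4\}\bigr)$
copies. This is fewer than tomography requires, and it agrees with the lower bound up to a universal constant for all $d$ and all small $\varepsilon$.
\end{abstract}

\section{Introduction}

Comparing two quantum states is a basic task in the certification of quantum devices, in cryptography and in quantum complexity theory. A state of dimension $d$ is a positive semidefinite $d\times d$ matrix of unit trace. The standard measures of closeness of two states $\rho$ and $\sigma$ are the trace distance and the Uhlmann fidelity,
\[
T(\rho,\sigma)=\tfrac12\|\rho-\sigma\|_1,\qquad F(\rho,\sigma)=\|\sqrt{\rho}\sqrt{\sigma}\|_1 ,
\]
where $\|\cdot\|_1$ is the trace norm. We refer to \cite{watrous} for their operational meaning and for general background.

One can estimate $T$ and $F$ to accuracy $\varepsilon$ by first estimating the two states. This takes of order $d^2/\varepsilon^2$ copies, see \cite{haah}, \cite{ow} and \cite{psw}, and for states of rank $r$ the dimension can be replaced by $r$, see \cite{lowe}. Merely testing whether $\rho=\sigma$ takes of order $d/\varepsilon^2$ copies, see \cite{bow}. For classical distributions it has long been known that the distance can be estimated from fewer observations than the distributions themselves, see \cite{valiant} and \cite{jhw}.

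In the quantum case such a gain was found only recently, for functionals of a single state. The first subquadratic bound for estimating the spectrum is in \cite{pstw}, and lower bounds of order $d^{2-\gamma}$ are in \cite{fow}. Wang \cite[Theorems 5.14 and 5.15]{wang} proved that
\begin{equation}\label{complexity}
\frac{d^2}{(\varepsilon\log d)^2+(\varepsilon\log d)^4}
\end{equation}
copies are necessary, up to a constant, both for the spectrum and for the trace distance. Bakshi, Singh and Tan \cite{bst} attained this bound for the spectrum, and the entropy was settled in \cite{cgw}. These upper bounds cover $T(\rho,\Id/d)$, but not $T(\rho,\sigma)$ or $F(\rho,\sigma)$, which are not functions of the two spectra. For general pairs the best upper bound known to us is still $d^2/\varepsilon^2$. We will show that \eqref{complexity} is the right order for both $T$ and $F$.

Throughout, an estimator is an arbitrary measurement with real outcomes on $\Omega=\rho^{\otimes n}\otimes\sigma^{\otimes n}$. We will use the fact that commuting Hermitian operators $O_i$ can be measured jointly, and that the outcomes $Z_i$ satisfy
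\begin{equation}\label{born}
\ex\Bigl[\Bigl|\sum_ic_iZ_i\Bigr|^2\Bigr]=\tr(\Omega X^*X),\qquad X=\sum_ic_iO_i,\quad c_i\in\mathbb{C}.
\end{equation}

Our method is taken from nonparametric inference for L\'evy processes. Gugushvili \cite{gug} estimates a L\'evy density by differentiating the logarithm of the characteristic function, inserting an estimator of that function, and inverting up to a cut-off frequency $1/h$. The error is controlled by a maximal inequality. To see why this is relevant, let $\delta_1,\ldots,\delta_d$ be the eigenvalues of $\Delta=\rho-\sigma$ and let $\xi$ be a standard complex Gaussian vector. The variable $\langle\xi,\Delta\xi\rangle$ is infinitely divisible, with characteristic function and L\'evy density
\[
\phi(t)=\frac{1}{\det(\Id-it\Delta)},\qquad \nu(x)=\frac1{|x|}\sum_{j:\,\delta_jx>0}e^{-x/\delta_j}.
\]
In particular $\int|x|\nu(x)dx=\|\Delta\|_1$. The differentiated L\'evy--Khintchine formula reads $\phi'(t)/\phi(t)=i\int e^{itx}x\nu(x)dx$. Put $P=1/\phi$. Taking real parts gives $\re(P'/P)=\sum_jt\delta_j^2/(1+t^2\delta_j^2)$, and hence
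\begin{equation}\label{inv}
\|\Delta\|_1=\frac2\pi\int_0^\infty\re\frac{P'(t)}{P(t)}\,\frac{dt}{t}.
\end{equation}
This is a form of Coulson's formula \cite{coulson}.

We cannot observe $\langle\xi,\Delta\xi\rangle$, so the empirical characteristic function needs a substitute. Let
\[
D(w)=\det(\Id-w_1\rho-w_2\sigma),\qquad w\in\mathbb{C}^2,
\]
so that $P(t)=D(it,-it)$, and assume $n\geq d$. For $I\subseteq\{1,\ldots,2n\}$ let $\Pi_I$ be the orthogonal projection that antisymmetrises the tensor factors in $I$, and write $\Pi_k$ for the same projection on $(\mathbb{C}^d)^{\otimes k}$. For $j+l\leq d$ let $O_{jl}$ be the average of $\Pi_I$ over the sets $I$ with $j$ elements in $\{1,\ldots,n\}$ and $l$ elements in $\{n+1,\ldots,2n\}$. These operators are not central, but they do commute. This is a consequence of the integrability of the Gaudin model, in the following form.

\begin{thm}[Mukhin, Tarasov and Varchenko {\cite[Section 2]{mtv}}; see also \cite{purbhoo}]\label{thm-mtv}
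Let $z_1,\ldots,z_N\in\mathbb{C}$. The elements
\[
\beta_k(u)=\sum_{|I|=k}\ \sum_{\pi\in S_I}\operatorname{sgn}(\pi)\,\pi\prod_{a\notin I}(u-z_a),\qquad 1\leq k\leq N,\quad u\in\mathbb{C},
\]
of the group algebra of $S_N$ commute with one another. Here $I$ runs over subsets of $\{1,\ldots,N\}$ and $S_I$ is the group of permutations of $I$.
\end{thm}

The assertion is a polynomial identity in the $z_a$, so these need not be distinct. Take $N=2n$, with $z_a=0$ for $a\leq n$ and $z_a=1$ for $a>n$. Then $\beta_k(u)$ acts as
\[
k!\sum_{j+l=k}\binom nj\binom nlu^{n-j}(u-1)^{n-l}O_{jl}.
\]
The polynomials in $u$ that occur here vanish to different orders at zero and are therefore linearly independent. Hence every $O_{jl}$ with $j+l=k\geq1$ is a linear combination of values of $\beta_k$, and all the $O_{jl}$ commute. We measure them jointly, call the outcomes $Z_{jl}$, and set
\begin{equation}\label{Dhat}
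\hat D(w)=\sum_{j+l\leq d}(-1)^{j+l}\binom{j+l}{j}Z_{jl}\,w_1^jw_2^l,\qquad \hat P(t)=\hat D(it,-it).
\end{equation}
Since $\det(\Id-Y)=\sum_k(-1)^k\tr(\Pi_kY^{\otimes k})$, the polynomial $\hat D$ is an unbiased estimator of $D$. Also $Z_{00}=Z_{10}=Z_{01}=1$, so that $\hat P(t)=1+O(t^2)$ at the origin.

The estimator $\hat P$ will be reliable up to a frequency $1/h$ of order $\sqrt n$. Beyond that frequency we replace the logarithm by a Taylor polynomial of degree $K$ in a variable $p$, where $t(p)=(1+p)/(h(1-p))$. Let $f(t)=1+O(t^2)$ be a rational function without zeros or poles in $[0,1/h]$. Define $\ell_k(f)$ by the expansion $\log\{f(t(p))/f(1/h)\}=\sum_{k\geq1}\ell_k(f)p^k$ at $p=0$, and put
\[
G(f)=\frac2\pi\int_0^{1/h}\re\frac{f'(t)}{f(t)}\frac{dt}t+\frac{2h}\pi\sum_{k=1}^K\gamma_k\re\ell_k(f),\qquad \gamma_k=\int_0^1\frac{2p^k\,dp}{(1+p)^2}.
\]
We will see that $G(P)=\tr g(\Delta)$, where $g$ is the smoothed absolute value
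\begin{equation}\label{g}
g(x)=\frac2\pi x\arctan\frac xh+\frac{2h}\pi\sum_{k=1}^K\frac{\gamma_k}k\bigl(1-\cos k\theta(x)\bigr),\qquad\theta(x)=2\arctan\frac xh .
\end{equation}
We write $g(x)=\sum_{k\geq1}g_kx^k$ for its Taylor series at zero.

The plug-in estimator $G(\hat P)$ is optimal for $n\geq d^2$. For smaller $n$ its bias must be corrected, and for this we use the positivity of $\rho$ and $\sigma$. Put
\begin{equation}\label{AB}
\Gamma=\Id+\frac8h(\rho+\sigma),\qquad A=\frac8h\Gamma^{-1/2}\rho\,\Gamma^{-1/2},\qquad B=\frac8h\Gamma^{-1/2}\sigma\,\Gamma^{-1/2},
\end{equation}
and $w(u,v)=-(8/h)(1-u,1-v)$. Then $A$ and $B$ are positive semidefinite, $A+B\leq\Id$, and
\begin{equation}\label{Lambda}
-\log\frac{D(w(u,v))}{D(w(0,0))}=-\log\det(\Id-uA-vB)=\sum_{j+l\geq1}\Lambda_{jl}u^jv^l
\end{equation}
near the origin. Define $\hat\Lambda_{jl}$ in the same way, with $\hat D$ in place of $D$ on the left. Although $A$ and $B$ do not commute, the $\Lambda_{jl}$ are, up to known factors, the moments of a positive measure. This follows from the next result.

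\begin{thm}[Hein\"avaara {\cite[Theorem 1.1]{heinavaara}}]\label{thm-hein}
For any two Hermitian matrices $A$ and $B$ of the same size there is a positive measure $\mu$ on $\mathbb{R}^2$ with the following property. If $f:\mathbb{R}\to\mathbb{R}$ is measurable and $f(x)/x$ is locally integrable, then for all real $u$ and $v$
\[
\int f(ux+vy)\,\mu(dx,dy)=\tr\,(Hf)(uA+vB),\qquad (Hf)(\lambda)=\int_0^1f(\lambda s)\frac{1-s}s\,ds .
\]
\end{thm}

We may therefore approximate $|x-y|$ by a polynomial in two commuting variables, as is done for classical distributions in \cite{jhw}. Let
\[
q(s)=\frac4\pi\sum_{k=1}^K\frac{1-\cos ks}{4k^2-1}.
\]
The product $q(\alpha+\beta)q(\alpha-\beta)$ is even in $\alpha$ and in $\beta$. It is thus a polynomial $Q(x,y)=\sum q_{jl}x^jy^l$ in $x=\sin^2(\alpha/2)$ and $y=\sin^2(\beta/2)$, with $q_{00}=0$. Introduce the linear functionals
\[
U(\Lambda)=\frac h4\sum_{j+l\geq1}\frac{q_{jl}\Lambda_{jl}}{(j+l+1)\binom{j+l}j},\qquad
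V(\Lambda)=\sum_{k=1}^dkg_k\Bigl(\frac h8\Bigr)^k\sum_{j+l=k}(-1)^l\Lambda_{jl}.
\]
Our estimator of the trace distance is
\begin{equation}\label{That}
\hat T=\begin{cases}\frac12G(\hat P),&n\geq d^2,\\[2pt] \frac12\bigl\{G(\hat P)+U(\hat\Lambda)-V(\hat\Lambda)\bigr\},&n<d^2.\end{cases}
\end{equation}
If $\hat P$ has a zero in $[0,1/h]$, or if $\hat D(w(0,0))=0$, we set $\hat T=0$.

Section \ref{results} contains the risk bound for $\hat T$, the reduction of fidelity to trace distance and the lower bound, together with comments. All proofs are given in Section \ref{proofs}.

\section{Results}\label{results}

We write $a\lesssim b$ if $a\leq Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. The rate of convergence will be
\[
\psi(n,d)=\frac{\min\{L,\sqrt L\}}{\log d},\qquad L=\frac d{\sqrt n}.
\]

\begin{cnd}\label{cnd-n}
The dimension and the number of copies satisfy $n\geq d\geq2$.
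\end{cnd}

This is needed to define $\hat D$. Nothing is lost by it, because $\psi(n,d)\gtrsim1$ for $n<d$. No assumption is made on the states.

\begin{cnd}\label{cnd-h}
The bandwidth is $h=2000/\sqrt n$ and the degree is $K=\lceil(\log d)/20\rceil$.
\end{cnd}

The numerical constants have not been optimised. The stochastic error grows exponentially in $K$, and this choice keeps $10^{4K}\lesssim\sqrt d$.

Our first tool is a bound on the relative error of $\hat D$. Put $\Phi=\hat D/D$. Let $v_1,\ldots,v_d$ be orthonormal eigenvectors of $\Delta$ belonging to $\delta_1,\ldots,\delta_d$, and let $\tau_j=\langle v_j,(\rho+\sigma)v_j\rangle$, so that $\sum_j\tau_j=2$.

\begin{thm}\label{thm-var}
Assume Condition \ref{cnd-n}. Let $w\in\mathbb{C}^2$ be such that $R=(\Id-w_1\rho-w_2\sigma)^{-1}$ exists, and put $S=\tr\{R(|w_1|^2\rho+|w_2|^2\sigma)R^*\}$. If $2eS\leq n$, then
\begin{equation}\label{var1}
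\ex[|\Phi(w)-1|^2]\leq 2eS/n .
\end{equation}
If $t$ is real and $4et^2\leq n$, then
\begin{equation}\label{var2}
\ex[(\re\Phi(it,-it)-1)^2]\leq\frac{t^4}n\sum_{j=1}^d\frac{\tau_j\delta_j^2}{(1+t^2\delta_j^2)^2}+\frac{60t^4}{n^2}.
\end{equation}
\end{thm}

The proof rests on the quantum Hoeffding decomposition, see \cite{guta}. The same decomposition is used in \cite{bst} and \cite{cgw} for unbiased estimators of traces of polynomials in one state. Here it is applied to a determinant, for which all components can be written down and summed. The logarithm is taken only afterwards. The next maximal inequality makes this legitimate, and it has the same role as Theorem 2.2 has in \cite{gug}.

\begin{thm}\label{thm-max}
Assume Condition \ref{cnd-n} and $nh^2\geq3000$. Then
\[
\ex\Bigl[\sup_{\re(1/t)\geq h/3}|\Phi(it,-it)-1|^2\Bigr]+\ex\Bigl[\sup_{|u|,|v|\leq1/2}|\Phi(w(u,v))-1|^2\Bigr]\leq\frac{5\cdot10^4}{nh^2},
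\]
where $t$, $u$ and $v$ are complex.
\end{thm}

We can now state the main result.

\begin{thm}\label{thm-main}
There is a universal constant $C$ such that, under Conditions \ref{cnd-n} and \ref{cnd-h}, the estimator \eqref{That} satisfies
\[
\operatorname{P}\bigl(|\hat T-T(\rho,\sigma)|\leq C\psi(n,d)\bigr)\geq 9/10
\]
for all states $\rho$ and $\sigma$ of dimension $d$.
\end{thm}

The tomographic estimator has error of order $L$. Theorem \ref{thm-main} gains a factor $\log d$ for $n\geq d^2$ and a factor $\sqrt L\log d$ for smaller $n$. In particular, any fixed accuracy is reached with $O(d^2/\log^4d)$ copies. As usual, the confidence level can be raised by taking the median of independent repetitions.

Fidelity needs no separate estimator.

\begin{thm}\label{thm-fid}
For all $n$ and $d$ there is a quantum channel that maps $\rho^{\otimes2n}\otimes\sigma^{\otimes2n}$, for any states $\rho$ and $\sigma$ of dimension $d$, to a mixture of states $\tau_+^{\otimes n}\otimes\tau_-^{\otimes n}$. Every pair $\tau_\pm$ in the mixture has dimension $2d$ and satisfies
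\[
T(\tau_+,\tau_-)=F(\rho,\sigma),\qquad \operatorname{rank}(\tau_++\tau_-)=\operatorname{rank}\rho+\operatorname{rank}\sigma .
\]
\end{thm}

The proof combines the random purification channel of \cite{twz} with a way of turning fidelity into trace distance that was used for quantum circuits in \cite{rosgen}. We turn to the lower bound.

\begin{thm}\label{thm-low}
There is a universal constant $c>0$ such that for all $n\geq1$, all $d\geq2$ and every estimator $\tilde F$ there are states $\rho$ and $\sigma$ of dimension $d$ with
\[
\operatorname{P}\bigl(|\tilde F-F(\rho,\sigma)|\geq c\min\{1,\psi(n,d)\}\bigr)>1/3 .
\]
The same holds with $T$ in place of $F$.
\end{thm}

For the trace distance this bound is due to Wang \cite{wang}, and we claim no priority for Theorem \ref{thm-low}. A short proof is included so that the characterisation below is self-contained and covers both functionals. It uses priors with matching moments, a method that goes back to \cite{lns} and was applied to spectral functionals of noisy matrices in \cite{thepaut}.

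\begin{cor}\label{cor}
There is a universal $\varepsilon_0>0$ such that for all $d\geq2$ and $0<\varepsilon\leq\varepsilon_0$ the least number of copies with which $T(\rho,\sigma)$ can be estimated to within $\varepsilon$, with probability at least $2/3$ for all pairs of states, is of order \eqref{complexity}. The same is true of $F(\rho,\sigma)$. If both states are known to have rank at most $r$, where $2\leq r\leq d$, both statements hold with $r$ in place of $d$.
\end{cor}

Thus comparing two unknown, noncommuting states costs no more than estimating the spectrum of one state. Our results concern only the number of copies. We do not show that the joint measurement of the $O_{jl}$ can be implemented by a small circuit, and we do not treat measurements restricted to a few copies at a time.

\section{Proofs}\label{proofs}

\begin{proof}[Proof of Theorem \ref{thm-var}]
Let $X=X(w)$ be the operator obtained from $\hat D(w)$ in \eqref{Dhat} by replacing $Z_{jl}$ with $O_{jl}$. It is invariant under permutations of the first $n$ tensor factors and of the last $n$. For all matrices $\rho'$ and $\sigma'$ of unit trace,
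\begin{equation}\label{unbiased}
\tr\{X(\rho'^{\otimes n}\otimes\sigma'^{\otimes n})\}=\det(\Id-w_1\rho'-w_2\sigma').
\end{equation}

Equip the operators on $(\mathbb{C}^d)^{\otimes2n}$ with the semi-inner product $\tr(\Omega Y^*Y')$, and denote the seminorm by $\|\cdot\|_\Omega$. Let $\rho_a=\rho$ for $a\leq n$ and $\rho_a=\sigma$ for $a>n$. Define $\cE_aY=\Id_a\otimes\tr_a(\rho_aY)$, where $\tr_a$ is the partial trace over factor $a$. The maps $\cE_a$ are commuting self-adjoint idempotents. Hence $X$ is the orthogonal sum of the components
\[
X_I=\prod_{a\in I}(1-\cE_a)\prod_{a\notin I}\cE_a\,X,\qquad I\subseteq\{1,\ldots,2n\},
\]
and $X_\emptyset=D(w)\Id$. Let $I$ have $j$ elements in the first half and $l$ in the second, put $k=j+l$, and write $(n)_j=n!/(n-j)!$. We claim that
\begin{equation}\label{component}
X_I=D(w)\frac{(-1)^kk!\,w_1^jw_2^l}{(n)_j(n)_l}\prod_{a\in I}(1-\cE_a)\bigl(\Pi_IR^{\otimes I}\bigr).
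\end{equation}

Both sides act only on the factors in $I$ and are annihilated by $\cE_a$ for $a\in I$. Every matrix is a multiple of $\rho_a$ plus a traceless matrix. It therefore suffices to compare the traces of the two sides against $\bigotimes_{a\in I}W_a$ with traceless $W_a$. For the left side this trace is
\[
x_I=\tr\Bigl\{X\Bigl(\bigotimes_{a\in I}W_a\otimes\bigotimes_{a\notin I}\rho_a\Bigr)\Bigr\}.
\]
In \eqref{unbiased} take $\rho'=\rho+\sum_{a\in I,a\leq n}s_aW_a$ and $\sigma'=\sigma+\sum_{a\in I,a>n}s_aW_a$, and extract the coefficient of $\prod_{a\in I}s_a$. By symmetry the left side gives $(n)_j(n)_lx_I$. The right side equals $D(w)\det\{\Id-w_1R(\rho'-\rho)-w_2R(\sigma'-\sigma)\}$, so it gives
\[
D(w)(-1)^kk!\,w_1^jw_2^l\tr\Bigl(\Pi_k\bigotimes_{a\in I}RW_a\Bigr).
\]
This proves \eqref{component}. In particular $X_I=0$ for $k>d$.

Projections do not increase the seminorm, and
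\[
\|\Pi_IR^{\otimes I}\|_\Omega^2=\tr\bigl\{\Pi_k\bigl((R\rho R^*)^{\otimes j}\otimes(R\sigma R^*)^{\otimes l}\bigr)\bigr\}=:m_{jl}\geq0 .
\]
Put $Y=R(|w_1|^2\rho+|w_2|^2\sigma)R^*$. Using $(n)_j\geq(n/e)^j$, we obtain for $1\leq k\leq d$
\begin{equation}\label{level}
\begin{split}
\sum_{|I|=k}\frac{\|X_I\|_\Omega^2}{|D(w)|^2}
&\leq k!\sum_{j+l=k}\binom kj\frac{|w_1|^{2j}|w_2|^{2l}m_{jl}}{(n)_j(n)_l}\\
&\leq k!\Bigl(\frac en\Bigr)^k\tr(\Pi_kY^{\otimes k})\leq\Bigl(\frac{eS}n\Bigr)^k .
\end{split}
\end{equation}
The last step holds because $\tr(\Pi_kY^{\otimes k})$ is the $k$th elementary symmetric function of the nonnegative eigenvalues of $Y$, and so is at most $(\tr Y)^k/k!$. Summation over $k\geq1$ and \eqref{born} give \eqref{var1}.

Now let $w=(it,-it)$ with $t$ real. At both $w$ and $\bar w$ we have $S\leq2t^2$. The variable $\re\Phi(w)-1$ is the measured value of
\[
\tfrac12\{X(w)/D(w)+X(\bar w)/D(\bar w)\}-\Id .
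\]
By \eqref{level} and convexity, the components of this operator with $|I|\geq2$ contribute at most $\sum_{k\geq2}(2et^2/n)^k\leq60t^4/n^2$ to its squared seminorm. By \eqref{component}, the component with $I=\{a\}$ is $\pm n^{-1}(1-\cE_a)$ applied to the matrix $t^2\Delta(\Id+t^2\Delta^2)^{-1}$ on factor $a$. These $2n$ components contribute at most $n^{-1}t^4\tr\{(\rho+\sigma)\Delta^2(\Id+t^2\Delta^2)^{-2}\}$, which is the first term in \eqref{var2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-max}]
Put $f(z)=\Phi(i/z,-i/z)-1$. This is a rational function with no poles in $\re z>0$, and it vanishes at infinity. At $w=(i/z,-i/z)$ we have $S=\sum_j\tau_j|z-i\delta_j|^{-2}$. On the line $\re z=h/6$ this is at most $72/h^2$, so \eqref{var1} applies there and yields
\[
\ex\int_{-\infty}^\infty|f(h/6+iy)|^2dy\leq\frac{2e}n\cdot\frac{12\pi}h .
\]
By Cauchy's formula for the half-plane and the Cauchy--Schwarz inequality,
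\[
|f(z)|^2\leq\frac{1}{4\pi(\re z-h/6)}\int_{-\infty}^\infty|f(h/6+iy)|^2dy,\qquad\re z>h/6 .
\]
Hence the first expectation in the theorem is at most $36e/(nh^2)$.

Next let $|u|,|v|\leq1$ and $w=w(u,v)$. The Hermitian part of $\Id-w_1\rho-w_2\sigma$ is at least $\Id$, so $R$ exists and has operator norm at most one. Thus $S\leq|w_1|^2+|w_2|^2\leq512/h^2$, and \eqref{var1} gives $\ex[|\Phi(w)-1|^2]\leq1024e/(nh^2)$. The function $\Phi(w(u,v))-1$ is analytic near the closed unit bidisc. By Cauchy's formula its squared modulus on $|u|,|v|\leq1/2$ is at most $16$ times its mean square over the unit torus. The second expectation is therefore at most $16384e/(nh^2)$. Finally, $16420e<5\cdot10^4$.
\end{proof}

Three deterministic lemmas are needed for the proof of Theorem \ref{thm-main}. Write $\chi(x)=|x|-g(x)$ and
\[
\Delta_*=\Gamma^{-1/2}\Delta\Gamma^{-1/2}=\frac h8(A-B).
\]

\begin{lem}\label{lem-g}
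We have $G(P)=\tr g(\Delta)$. For real $x$ we have $0\leq\chi(x)\leq3h/K$, and $|x\chi'(x)|\leq3h/K$ if $x\neq0$. Moreover $|g_k|\lesssim h3^K(2/h)^k$ for all $k\geq1$.
\end{lem}

\begin{proof}
Let $\theta=\theta(x)$, so that $e^{i\theta}=(h+ix)/(h-ix)$. A direct computation gives
\begin{equation}\label{cayley}
\log\frac{1-it(p)x}{1-ix/h}=\log\frac{1-pe^{i\theta}}{1-p}=\sum_{k\geq1}\frac{1-e^{ik\theta}}kp^k,\qquad|p|<1 .
\end{equation}
Hence $\re\ell_k(P)=\sum_j(1-\cos k\theta(\delta_j))/k$. Since $\int_0^{1/h}x^2(1+t^2x^2)^{-1}dt=x\arctan(x/h)$, the first claim follows.

We have $x^2/(1+t^2x^2)=t^{-1}\frac{d}{dt}\log|1-itx|$. Substituting $t=t(p)$ and using \eqref{cayley}, we get
\begin{align*}
\int_{1/h}^\infty\frac{x^2\,dt}{1+t^2x^2}&=h\int_0^1\frac{1-p}{1+p}\sum_{k\geq1}p^{k-1}(1-\cos k\theta)\,dp\\
&=h\sum_{k\geq1}\frac{\gamma_k}k(1-\cos k\theta).
\end{align*}
Here all terms are nonnegative, and the last step is an integration by parts. The integral over $(0,\infty)$ equals $\pi|x|/2$, and so
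\[
\chi(x)=\frac{2h}\pi\sum_{k>K}\frac{\gamma_k}k(1-\cos k\theta).
\]
The sequence $\gamma_k$ is decreasing and $\gamma_k\leq2/(k+1)$. This gives $0\leq\chi\leq8h/(\pi(K+1))$. By Abel summation the series $\sum_{k>K}\gamma_k\sin k\theta$ converges locally uniformly for $0<|\theta|<\pi$, and its modulus is at most $\gamma_{K+1}/|\sin(\theta/2)|$. Since $x\theta'(x)=\sin\theta$, we obtain $|x\chi'(x)|\leq4h\gamma_{K+1}/\pi\leq3h/K$.

Finally, \eqref{g} is analytic in the complex disc $|x|<h$. For $|x|\leq h/2$ we have $|e^{\pm i\theta}|\leq3$, and thus $|g(x)|\lesssim h3^K$. Cauchy's estimate gives the bound on $g_k$.
\end{proof}

\begin{lem}\label{lem-compare}
We have $|\tr\chi(\Delta)-\tr\chi(\Delta_*)|\leq12\sqrt{dh}/K$.
\end{lem}

\begin{proof}
Suppose first that $\Delta$ is invertible, and order its eigenvalues. Since $\Gamma\geq\Id$, Ostrowski's theorem \cite[Theorem 4.5.9]{horn} shows that the ordered eigenvalues of $\Delta_*$ are $\vartheta_j\delta_j$ with $0<\vartheta_j\leq1$. Comparing determinants gives $\prod_j\vartheta_j=1/\det\Gamma$. By Lemma \ref{lem-g},
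\[
|\tr\chi(\Delta)-\tr\chi(\Delta_*)|\leq\frac{3h}K\sum_j\log\frac1{\vartheta_j}=\frac{3h}K\log\det\Gamma .
\]
This argument applies to any invertible Hermitian matrix in place of $\Delta$, with $\Gamma$ held fixed. By continuity the inequality extends to singular $\Delta$. Since $\log(1+x)\leq\sqrt x$, we have $\log\det\Gamma\leq\sqrt{8/h}\,\tr\sqrt{\rho+\sigma}\leq4\sqrt{d/h}$.
\end{proof}

\begin{lem}\label{lem-Q}
We have $\bigl|\|\Delta_*\|_1-U(\Lambda)\bigr|\lesssim\sqrt{dh}/K$ and $\sum_{j,l}|q_{jl}|2^{j+l}\leq5\cdot10^{4K}$.
\end{lem}

\begin{proof}
The Fourier series
\begin{equation}\label{sine}
|\sin(s/2)|=-\frac2\pi\sum_{k\in\mathbb{Z}}\frac{e^{iks}}{4k^2-1}=\frac4\pi\sum_{k\geq1}\frac{1-\cos ks}{4k^2-1}
\end{equation}
shows that $0\leq q(s)\leq|\sin(s/2)|\leq q(s)+1/K$. Let $x=\sin^2(\alpha/2)$, $y=\sin^2(\beta/2)$ and $s_\pm=|\sin((\alpha\pm\beta)/2)|$. Then $|x-y|=s_+s_-$ and $s_\pm\leq\sqrt x+\sqrt y$. Consequently
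\begin{equation}\label{approx}
0\leq|x-y|-Q(x,y)\leq\frac{s_++s_-}K\leq\frac{2(\sqrt x+\sqrt y)}K,\qquad 0\leq x,y\leq1 .
\end{equation}

Let $\mu$ be the measure of Theorem \ref{thm-hein} for the matrices in \eqref{AB}. Taking $f(x)=(-x)_+$ with $(u,v)=(1,0)$ and $(0,1)$, and then $f(x)=(x-1)_+$ with $(u,v)=(1,1)$, we see that $\mu$ is concentrated on the triangle $x,y\geq0$, $x+y\leq1$. The choices $f(x)=|x|$ and $f(x)=|x|^{1/2}$ give
\[
\int|x-y|\,d\mu=\frac12\|A-B\|_1,\qquad\int(\sqrt x+\sqrt y)\,d\mu=\frac43(\tr\sqrt A+\tr\sqrt B).
\]
The choice $f(x)=x^k$ gives $\tr(uA+vB)^k=k(k+1)\int(ux+vy)^kd\mu$. The series in \eqref{Lambda} equals $\sum_k\tr(uA+vB)^k/k$, so
\[
\Lambda_{jl}=(j+l+1)\binom{j+l}j\int x^jy^l\,d\mu .
\]
Therefore $U(\Lambda)=(h/4)\int Q\,d\mu$, whereas $\|\Delta_*\|_1=(h/4)\int|x-y|\,d\mu$. Furthermore $\tr\sqrt A\leq\sqrt{d\tr A}\leq\sqrt{8d/h}$, and likewise for $B$. The first claim now follows from \eqref{approx}.

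Since $|q|\leq1$, we can write $Q=\sum_{a,b=0}^{2K}c_{ab}\cos a\alpha\cos b\beta$ with $|c_{ab}|\leq4$. Here $\cos a\alpha=C_a(1-2x)$, where $C_a$ is the Chebyshev polynomial. As a polynomial in $x$, it has only positive roots, so its coefficients alternate in sign. The sum of their absolute values weighted by $2^j$ is therefore $C_a(5)\leq10^a$. Hence $\sum|q_{jl}|2^{j+l}\leq4(\sum_{a\leq2K}10^a)^2\leq5\cdot10^{4K}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\mathcal{G}$ be the event that both suprema in Theorem \ref{thm-max} are at most $1/4$. By Markov's inequality $\operatorname{P}(\mathcal{G})\geq19/20$. On $\mathcal{G}$ we have $|\Phi-1|\leq1/2$ on both regions, so the principal branch of $\log\Phi$ is analytic there and has modulus at most one. In particular $\hat T$ is given by \eqref{That}.

We first bound $E_1=G(P)-G(\hat P)$. Put $f(t)=\Phi(it,-it)=\hat P(t)/P(t)$, so that $E_1=-G(f)$. The region $\re(1/t)\geq h/3$ contains the interval $(0,1/h]$ and the points $t(p)$ with $|p|\leq1/2$. Hence $|\ell_k(f)|\leq2^k$ on $\mathcal{G}$. An integration by parts gives
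\[
\int_0^{1/h}\re\frac{f'(t)}{f(t)}\frac{dt}t=h\log|f(1/h)|+\int_0^{1/h}\log|f(t)|\frac{dt}{t^2}.
\]
Since $|\log(1+z)-z|\leq|z|^2$ for $|z|\leq1/2$, on $\mathcal{G}$ we obtain
\[
|E_1|\lesssim h2^K+W,\qquad W=\int_0^{1/h}\bigl(|\re f(t)-1|+|f(t)-1|^2\bigr)\frac{dt}{t^2}.
\]
Both parts of Theorem \ref{thm-var} apply for $0<t\leq1/h$, with $S\leq2t^2$. They give
\[
\ex[W]\lesssim\int_0^{1/h}\Bigl(\frac1{\sqrt n}\sum_j\frac{\sqrt{\tau_j}\,|\delta_j|}{1+t^2\delta_j^2}+\frac1n\Bigr)dt\lesssim\frac1{\sqrt n}\sum_j\sqrt{\tau_j}+\frac1{nh}\lesssim h\sqrt d .
\]
From now on we work on the event $\mathcal{G}\cap\{W\leq20\ex[W]\}$, which has probability at least $9/10$. On this event $|E_1|\lesssim h\sqrt d$.

Suppose that $n\geq d^2$. By Lemma \ref{lem-g},
\[
\bigl|\|\Delta\|_1-2\hat T\bigr|=|E_1+\tr\chi(\Delta)|\lesssim h\sqrt d+\frac{dh}K\lesssim\frac L{\log d},
\]
which is the assertion in this case.

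Suppose now that $d\leq n<d^2$. We have $\|\Delta\|_1=G(P)+\tr\chi(\Delta)$ and $\|\Delta_*\|_1=\tr g(\Delta_*)+\tr\chi(\Delta_*)$. Hence $\|\Delta\|_1-2\hat T=E_1+\cdots+E_5$, where
\begin{align*}
E_2&=\tr\chi(\Delta)-\tr\chi(\Delta_*),&E_3&=\|\Delta_*\|_1-U(\Lambda),\\
E_4&=V(\Lambda)-\tr g(\Delta_*),&E_5&=U(\Lambda-\hat\Lambda)-V(\Lambda-\hat\Lambda).
\end{align*}
Lemmas \ref{lem-compare} and \ref{lem-Q} give $|E_2|+|E_3|\lesssim\sqrt{dh}/K$.

Setting $v=-u$ in \eqref{Lambda} shows that $k\sum_{j+l=k}(-1)^l\Lambda_{jl}=\tr(A-B)^k$. Thus $V(\Lambda)=\sum_{k\leq d}g_k\tr\Delta_*^k$. The operator norm of $\Delta_*$ is at most $h/8$, so Lemma \ref{lem-g} yields
\[
|E_4|\lesssim dh3^K\sum_{k>d}4^{-k}\lesssim h3^K .
\]

For $j+l\geq1$ the differences $\Lambda_{jl}-\hat\Lambda_{jl}$ are the Taylor coefficients of $\log\Phi(w(u,v))$. On $\mathcal{G}$ they are at most $2^{j+l}$ in modulus, by Cauchy's estimate. Lemmas \ref{lem-g} and \ref{lem-Q} then give
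\[
|E_5|\lesssim h10^{4K}+h3^K\sum_{k\geq1}k(k+1)2^{-k}\lesssim h\sqrt d .
\]

Altogether the error is $\lesssim\sqrt{dh}/K+h\sqrt d$. Since $n\geq d$, we have $K\sqrt h\lesssim1$, and so the second term is bounded by a multiple of the first. The first term is $\lesssim\sqrt L/\log d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fid}]
We first recall the random purification channel of \cite{twz}, in the form given in \cite{girardi}. Let $\iota=\sum_ie_i\otimes e_i\in\mathbb{C}^d\otimes\mathbb{C}^d$. We call the first factor the system and the second the environment. Put
\[
R_0=\int\bigl\{(\Id\otimes\mathsf{U})\iota\iota^*(\Id\otimes\mathsf{U}^*)\bigr\}^{\otimes2n}d\mathsf{U},
\]
where the integral is with respect to Haar measure on the unitary group. The partial trace of $R_0$ over the environments is the identity, so $Y\mapsto R_0^{1/2}(Y\otimes\Id)R_0^{1/2}$ is a channel. By invariance of Haar measure, $R_0$ commutes with $Y^{\otimes2n}\otimes\Id$ for every unitary $Y$. This is a polynomial identity in $Y$, so it holds for every matrix $Y$. Hence the channel maps $\rho^{\otimes2n}$ to the average of $(xx^*)^{\otimes2n}$ over the purifications $x=(\sqrt\rho\otimes\mathsf{U})\iota$ of $\rho$.

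Apply this channel to the copies of $\rho$ and, separately, to those of $\sigma$. We may then condition on the purifications $x$ of $\rho$ and $y$ of $\sigma$, of which we hold $2n$ copies each. Draw $k$ from the binomial distribution with parameters $2n$ and $1/2$. Keep $2n-k$ copies of $x$ and $k$ copies of $y$. Prepare $2n$ qubits in the uniform superposition of the strings with exactly $k$ ones. Controlled on the string, permute the registers so that the copies of $y$ sit at the positions of the ones. The result is the normalised component with $k$ ones of $z_\varphi^{\otimes2n}$, up to a phase, where
\[
z_\varphi=(e_0\otimes x+e^{i\varphi}e_1\otimes y)/\sqrt2
\]
and $e_0,e_1$ is the basis of a qubit. Averaging over $k$ therefore produces the average of $(z_\varphi z_\varphi^*)^{\otimes2n}$ over a uniform $\varphi\in[0,2\pi)$.

Now discard the systems, and apply $\operatorname{diag}(1,-1)$ to the last $n$ qubits. Given $x$, $y$ and $\varphi$, we are left with $\tau_+^{\otimes n}\otimes\tau_-^{\otimes n}$, where
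\[
\tau_\pm=\frac12\begin{pmatrix}\tr_{\rm sys}xx^*&\pm Y\\ \pm Y^*&\tr_{\rm sys}yy^*\end{pmatrix},\qquad Y=e^{-i\varphi}\tr_{\rm sys}xy^* .
\]
By Uhlmann's theorem, see \cite[Chapter 3]{watrous},
\[
T(\tau_+,\tau_-)=\|Y\|_1=\max_{\mathsf{U}}|\langle y,(\Id\otimes\mathsf{U})x\rangle|=F(\rho,\sigma).
\]
The diagonal blocks have the same ranks as $\rho$ and $\sigma$, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-low}]
For $d$ below any fixed bound, take $\sigma=\operatorname{diag}(1,0,\ldots,0)$ and $\rho=\operatorname{diag}(p,1-p,0,\ldots,0)$. Then $F=\sqrt p$ and $T=1-p$, and the two-point bound for a Bernoulli parameter gives the claim. For large $d$ it suffices to treat $F$. Indeed, by Theorem \ref{thm-fid}, an estimator of $T$ from $n$ copies in dimension $d$ yields an equally accurate estimator of $F$ from $2n$ copies in dimension $\lfloor d/2\rfloor$.

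So let $d$ be large, and put $N=\lceil2\log_2d\rceil$. We may assume that $n\geq d^2/N^4$, that is, $L\leq N^2$. Smaller $n$ reduce to $n=\lceil d^2/N^4\rceil$, because copies can be discarded and $\psi\asymp1$ at that value.

We start with two distributions on the circle. Let
\[
J(s)=\frac3{N(2N^2+1)}\Bigl(\frac{\sin(Ns/2)}{\sin(s/2)}\Bigr)^4
\]
be the Jackson kernel. It is a nonnegative trigonometric polynomial of degree $2N-2$, with mean one and nonnegative Fourier coefficients. Also $J(0)\geq N$, and the mean of $J(s)\sin^2(s/2)$ is at most $3/(2N^2)$. For $i=0,1$ let $\pi_i$ give mass $J(s)/(3N)$ to each point $s=(2j+i)\pi/(3N)$, $0\leq j<3N$. If $f$ has an absolutely convergent Fourier series, then
\[
\int f\,d\pi_i=\sum_{k\in\mathbb{Z}}(-1)^{ik}\,\widehat{Jf}(3Nk),
\]
where $i\in\{0,1\}$ is the index of the distribution and the hat denotes a Fourier coefficient. Thus $\pi_0$ and $\pi_1$ are probability measures, and both integrate any trigonometric polynomial $f$ of degree at most $N$ to the mean of $Jf$. For $f(s)=|\sin(s/2)|$, formula \eqref{sine} shows that $\widehat{Jf}(3Nk)\leq0$ for odd $k$ and that $\widehat{Jf}(3N)\leq-2J(0)/(100\pi N^2)$. Hence
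\begin{equation}\label{gap}
\int|\sin(s/2)|\,d(\pi_1-\pi_0)\geq\frac1{25\pi N}.
\end{equation}

Next we define two priors on $\rho$. Put
\[
d_1=d-1,\qquad m=\lfloor d_1/2\rfloor,\qquad b=\min\{d/16,n/d\},\qquad a=\sqrt{bd}/4 .
\]
Then $b\leq a\leq\sqrt n/4$ and $a\asymp\min\{d,\sqrt n\}$. Let $u_1,\ldots,u_m$ be the first columns of a Haar unitary matrix of size $d_1$. Under prior $i$, let $s_1,\ldots,s_m$ be drawn independently from $\pi_i$, and put $\lambda_j=a\sin^2(s_j/2)$. Set
\[
M=\Bigl(b\,\Id_{d_1}+\sum_{j=1}^m(\lambda_j-b)u_ju_j^*\Bigr)\oplus(4n),\qquad\rho=\frac M{\tr M},\qquad\sigma=\frac{\Id_{d_1}}{d_1}\oplus(0).
\]
The state $\sigma$ is fixed, so its copies carry no information.

We show that the fidelities under the two priors are separated. The first $N$ moments of $\lambda_j$ are the same under both, and $\ex[\lambda_j]\leq3a/(2N^2)$. Since $L\leq N^2$, the common mean $\bar t$ of $\tr M$ lies in $[4n,6n]$. We have $F(\rho,\sigma)=Y/\sqrt{d_1\tr M}$ with $Y=(d_1-m)\sqrt b+\sum_j\sqrt{\lambda_j}$. Put $F_*=Y/\sqrt{d_1\bar t}$. By \eqref{gap}, the means of $F_*$ under the two priors differ by an amount
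\[
\eta\gtrsim\frac1N\sqrt{\frac{da}n}\asymp\psi(n,d).
\]
Under either prior the standard deviation of $F_*$ is $\lesssim\sqrt{a/n}/N\lesssim\eta/\sqrt d$. Since $F\leq1$, we also have $|F-F_*|\leq|\tr M-\bar t|/\bar t$. The right side has root mean square $\lesssim a\sqrt d/(Nn)\lesssim\eta n^{-1/4}$. So under either prior $F$ lies within $\eta/4$ of the corresponding mean of $F_*$ with probability $1-o(1)$. Here and below $o(1)$ refers to $d\to\infty$ and is uniform in $n$.

We now show that the priors cannot be distinguished. Let
\[
\omega(M)=e^{-\tr M}\bigoplus_{k\geq0}\frac{M^{\otimes k}}{k!}.
\]
This state consists of a Poisson number of copies of $\rho$, with mean $\tr M\geq4n$. Let $\bar\omega_i$ be its average under prior $i$. We pass from $\bar\omega_0$ to $\bar\omega_1$ by changing the law of one $s_j$ at a time. In step $j$, condition on $(u_k,s_k)$ for all $k\neq j$. Then $M=M_0+\vartheta uu^*$, where $M_0$ is fixed, $\vartheta=\lambda_j-b\in[-a,a]$, and $u$ is uniform on the unit sphere of a subspace on which $M_0=b\,\Id$. This subspace has dimension $d_2=d_1-m+1\geq d/4$. We work on the range of $M_0$, so that $M_0$ is invertible. For $M'=M_0+\vartheta'u'u'^*$ of the same form, summing the exponential series gives
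\[
\tr\{\omega(M)\omega(M_0)^{-1}\omega(M')\}=\exp\bigl(\vartheta\vartheta'|\langle u,u'\rangle|^2/b\bigr).
\]
For independent uniform $u$ and $u'$ we have $\ex[|\langle u,u'\rangle|^{2k}]\leq k!/d_2^k$. Let $\Xi$ be the difference of the conditional averages of $\omega(M)$ before and after the step. Let $\zeta_k$ be the difference of the $k$th moments of $\vartheta$ under $\pi_0$ and $\pi_1$. Then $\zeta_k=0$ for $k\leq N$, and $|\zeta_k|\leq2a^k$ for all $k$. By the Cauchy--Schwarz inequality and the bound $a^2\leq bd_2/4$,
\[
\|\Xi\|_1^2\leq\tr\{\Xi\,\omega(M_0)^{-1}\Xi\}\leq\sum_{k>N}\frac{\zeta_k^2}{(bd_2)^k}\leq4\sum_{k>N}4^{-k}\leq4^{1-N}.
\]
Averaging over the conditioning and summing over the $m$ steps, we obtain $\|\bar\omega_0-\bar\omega_1\|_1\leq2m2^{-N}\leq1/d$.

Suppose that some estimator based on $n$ copies had error less than $\eta/4$ with probability at least $2/3$ for all pairs of states. The state $\omega(M)$ contains at least $n$ copies with probability $1-o(1)$. Apply the estimator to $n$ of them, and compare the result with the midpoint of the two means of $F_*$. This is a test between $\bar\omega_0$ and $\bar\omega_1$ whose error probabilities sum to at most $2/3+o(1)$. For any test this sum is at least $1-\|\bar\omega_0-\bar\omega_1\|_1/2\geq1-1/(2d)$. For large $d$ this is a contradiction.
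\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The equation $\psi(n,d)=\varepsilon$ has a solution $n$ of order \eqref{complexity}, and this order is $\gtrsim d$. Also $\psi(\kappa n,d)\leq\kappa^{-1/4}\psi(n,d)$ for $\kappa\geq1$. The first two statements thus follow from Theorems \ref{thm-main}, \ref{thm-fid} and \ref{thm-low}.

For states of rank at most $r$, the lower bound follows by embedding $\mathbb{C}^r$ in $\mathbb{C}^d$. For the upper bound we may assume $d>2r$. The $O_{jl}$ are linear combinations of permutations of the tensor factors, so they leave $\mathcal{V}^{\otimes2n}$ invariant for every subspace $\mathcal{V}$. Choose $\mathcal{V}$ of dimension $2r$ containing the range of $\rho+\sigma$. If we run the estimator with $2r$ in place of $d$, which requires no knowledge of $\mathcal{V}$, its outcome has the same law as for the restrictions of the states to $\mathcal{V}$. Hence Theorem \ref{thm-main} applies with dimension $2r$. For the fidelity we apply the same argument to $\tau_\pm$, using the rank statement of Theorem \ref{thm-fid}.
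\end{proof}

\end{document}
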